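\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\Declare­MathOperatorFix

\begin{document}

\title[Nodal ground states over cones]{Nodal ground states over cones and Payne's conjecture for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $p>1$ and a bounded convex domain $\Omega\subset\R^2$, we consider the ground states of the $p$-Laplacian relative to the open cone of sign-changing functions, i.e.\ its second Dirichlet eigenfunctions. We show that the nodal set of each of them is a simple arc joining two distinct points of $\partial\Omega$. This proves Payne's nodal line conjecture for the $p$-Laplacian in convex planar domains, with no symmetry or smoothness assumption. The result holds along the whole first curve of the Fu\v c\'ik spectrum. An application to superlinear equations is given.
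\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many elliptic problems are solved by minimizing an energy, or a Rayleigh quotient, under a natural constraint. Figueiredo, Ramos Quoirin and Silva \cite{FRS} carried out this procedure inside an open cone $Y$, and obtained what they call \emph{ground states relative to $Y$}; see also \cite{PRSS}. Such arguments give existence, but say little about the shape of the solution. A classical question about shape concerns the open cone $Y_0$ of sign-changing functions and the problem
\begin{equation}\label{eig}
-\Delta_pu=\lambda|u|^{p-2}u,\qquad u\in W_0^{1,p}(\Omega).
\end{equation}
The least $\lambda$ for which \eqref{eig} has a solution in $Y_0$ is the second eigenvalue $\lambda_2(p)$. \emph{Must the nodal set of such a solution reach $\partial\Omega$?}

For $p=2$ this is the nodal line conjecture of Payne \cite{P1}. For convex planar domains it was proved under symmetry assumptions in \cite{P2,L1}, for long thin domains in \cite{J}, for smooth domains by Melas \cite{Me}, and in general by Alessandrini \cite{A1}. Convex domains of higher dimension have recently been treated by Sun \cite{Su}. The conjecture fails in some multiply connected domains \cite{HHN}.

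For $p\ne2$, the results we know of rely on symmetry. Second eigenfunctions of a ball are not radial \cite{BDG,ADS}. Bobkov and Kolonitskii \cite{BK} proved the conjecture for Steiner symmetric domains, and circularly symmetric domains are considered in \cite{B}. The purpose of this article is to prove it for \emph{every} bounded convex planar domain, every $p>1$ and every second eigenfunction (Theorem \ref{main}). In fact we deal with the more general problem
\begin{equation}\label{P}
-\Delta_pu=\lambda g(u),\quad u\in W_0^{1,p}(\Omega),\qquad
g(t):=\begin{cases}a|t|^{p-2}t,&t\ge0,\\ b|t|^{p-2}t,&t<0,\end{cases}
\end{equation}
where $a,b>0$. As $a/b$ varies, this covers the first nontrivial curve of the Fu\v c\'ik spectrum \cite{CFG}.

Melas deforms a disc into $\Omega$, and studies the first domain at which the conjecture fails. Two obstacles appear when $p\ne2$. Second eigenfunctions do not form a linear space, so they might jump along the deformation without passing through any intermediate configuration. Moreover, the linearized equation degenerates at the critical points of $u$.

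We therefore move in the opposite direction, and give up absolute minimality. The argument has three parts:
\begin{itemize}
\item The second eigenfunctions having a closed nodal line form a compact set, which is separated from the other ones by an open cone $Y\subset Y_0$.
\item Minimizing a smooth homogeneous approximation of the problem over $Y$, we get a relative ground state having a closed nodal line and Morse index one.
\item Such a solution is nondegenerate up to scaling, and it can be continued while the domain is deformed into a disc, where it cannot exist.
\end{itemize}

Several ingredients come from earlier work. The functions $\partial_1u+tu$ and the connectedness argument in $t$ go back to \cite{Me}. The boundary identities giving nondegeneracy, and their use along a continuation, are due to Lin \cite{L1,L2}. The homogeneous regularization of $|\nabla u|^p$ is that of Sakaguchi \cite{Sa}, and the deformation of paths in Lemma \ref{crit} follows \cite{CFG}. Our study of the complex gradient builds on \cite{BN,Ma}.

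The article is organized as follows. Section 2 contains the main results and a lemma on relative ground states. In Section 3 we study solutions of Morse index one for two classes of functionals. The main results are proved in Section 4, and Section 5 is devoted to an application.

\subsection*{Notation}
\begin{itemize}
\item $\Omega\subset\R^2$ is a bounded convex domain with outer normal $\nu$, $p>1$, and $X:=W_0^{1,p}(\Omega)$. Functions in $X$ are extended by zero.
\item A \emph{collar} is a set $\{x\in\Omega:\dist(x,\partial\Omega)<\delta\}$ with $\delta>0$ small. It is connected.
\item $v_+:=\max(v,0)$ and $v_-:=\min(v,0)$, so that $v=v_++v_-$.
\item $Y_0:=\{v\in X: v_+\ne0\ne v_-\}$, and $\Pi v:=v_+/\|v_+\|_p+v_-/\|v_-\|_p$ for $v\in Y_0$.
\item $G(t):=tg(t)$.
\item A \emph{nodal domain} of a continuous function $v$ is a component of $\{v\ne0\}$.
\item $c,C$ are positive constants which may change from line to line.
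\end{itemize}

\section{Main results}

\subsection{The nodal line theorem}
We set
$$\lambda_*:=\inf_{v\in Y_0}\max\left\{\frac{\int_\Omega|\nabla v_+|^p}{\int_\Omega G(v_+)},\frac{\int_\Omega|\nabla v_-|^p}{\int_\Omega G(v_-)}\right\}.$$

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a bounded convex domain, $p>1$ and $a,b>0$. Then $\lambda_*$ is the least $\lambda$ for which \eqref{P} has a sign-changing solution. If $u$ is any sign-changing solution with $\lambda=\lambda_*$, then $\{x\in\Omega:u(x)=0\}$ is a simple $C^1$ curve on which $\nabla u\ne0$, and its two ends converge to two distinct points of $\partial\Omega$.

In particular, this holds for every eigenfunction of \eqref{eig} associated with $\lambda_2(p)$.
\end{theorem}

We shall work with functionals $I(v)=\int_\Omega L(v,\nabla v)$ of two kinds:
\begin{itemize}
\item[(L0)] $L(t,\xi)=\frac1p\left(|\xi|^p-\lambda G(t)\right)$, with $\lambda>0$.
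\item[(L1)] $L$ is positively $p$-homogeneous on $\R\times\R^2$ and radial in $\xi$. Away from the origin, $L$ is smooth and $L_{\xi\xi}$ is positive definite.
\end{itemize}
In both cases $I\in C^1(X,\R)$, $I(v)=I(v_+)+I(v_-)$ and $I(v)\ge-C\|v\|_p^p$. By Euler's identity, $I(u_\pm)=0$ if $I'(u)=0$. Theorem \ref{main} will be deduced from the next result.

\begin{theorem}\label{smooth}
Assume (L1), and that $\partial\Omega$ is smooth with positive curvature. Let $u\in C^\infty(\overline\Omega)$ be a sign-changing critical point of $I$ such that $(u,\nabla u)\neq0$ in $\overline\Omega$. Then the Morse index of $u$ is at least two.
\end{theorem}

\subsection{Ground states relative to nodal cones}
A \emph{nodal cone} is a set $Y=\{v\in Y_0:\Pi v\in O\}$, where $O$ is open in $L^p(\Omega)$. It is an open cone of $X$. Minimality relative to $Y$ is expressed by the following condition:
\begin{itemize}
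\item[(HY)] No $v\in Y$ satisfies both $I(v_+)<0$ and $I(v_-)<0$.
\end{itemize}
Under (L0) with $\lambda=\lambda_*$, it holds for $Y=Y_0$.

\begin{lem}\label{crit}
Assume (L0) or (L1), and (HY) for a nodal cone $Y$. If $v\in Y$ and $I(v_\pm)\le0$, then $\gamma(\theta):=\theta v_++(1-\theta)v_-$ is a critical point of $I$ for some $\theta\in[0,1]$.
\end{lem}

\begin{proof}
Otherwise there is a continuous $\phi:[0,1]\to X$ with $I'(\gamma(\theta))\phi(\theta)\le-2$. Since $I\circ\gamma\le0$, the functions $w_\theta:=\gamma(\theta)+s\phi(\theta)$ satisfy $I(w_\theta)\le-s$ for all $\theta$, if $s>0$ is small.

Fix $\sigma\in(1/p,1)$ and let $\theta\in[s^\sigma,1-s^\sigma]$. As $\|(w_\theta)_\pm-\gamma(\theta)_\pm\|_p\le Cs$, we have $\|\Pi w_\theta-\Pi v\|_p\le Cs^{1-\sigma}$, so $w_\theta\in Y$. At $\theta=s^\sigma$ we have $I((w_\theta)_+)\ge-Cs^{\sigma p}$, and hence $I((w_\theta)_-)<0$. Likewise $I((w_\theta)_+)<0$ at $\theta=1-s^\sigma$. Thus the two open sets $\{\theta:I((w_\theta)_\pm)<0\}$ are nonempty and cover the interval. They intersect, which contradicts (HY).
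\end{proof}

\section{Two classes of functionals}

In this section $u$ is a \emph{solution}, i.e.\ a nonzero critical point of $I$, under (L0) or (L1). Under (L1) we also require that $\partial\Omega$ be smooth and $u\in C^1(\overline\Omega)\cap W^{2,2}(\Omega)$.

We use the following regularity theorem \cite{T,Lb}:
\begin{itemize}
\item[(R)] Let $D\mathcal A(\xi)\eta\cdot\eta\ge c|\xi|^{p-2}|\eta|^2$ and $|D\mathcal A(\xi)|\le C|\xi|^{p-2}$. A bounded weak solution of $|\mathrm{div}\,\mathcal A(\nabla v)|\le C(1+|\nabla v|)^p$ satisfies interior $C^{1,\alpha}$ estimates depending only on these data and on $\|v\|_\infty$. It is $C^{1,\alpha}$ up to any smooth boundary portion where it vanishes.
\end{itemize}

Under (L0), $u$ is bounded, of class $C^{1,\alpha}_{loc}$, and $C^2$ where $\nabla u\ne0$. One-dimensional barriers at the supporting lines give $|u|\le C\dist(\cdot,\partial\Omega)$, so $u$ is Lipschitz by (R). Since $\Omega$ is convex and $\Delta_pu\in L^2(\Omega)$, a theorem of Cianchi and Maz'ya \cite{CM} gives
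\begin{equation}\label{CM}
|\nabla u|^{p-2}\nabla u\in W^{1,2}(\Omega).
\end{equation}
If $u\ge0$, then $u>0$ by the strong maximum principle.

Under (L1), a $C^1$ critical point is smooth where $(u,\nabla u)\ne0$. There it satisfies
\begin{equation}\label{nd}
|\tr(AD^2u)|\le C(|u|+|\nabla u|),
\end{equation}
with $A=(|u|+|\nabla u|)^{2-p}L_{\xi\xi}(u,\nabla u)$ uniformly elliptic. So Hopf's lemma applies in any disc where $u\neq0$.

\subsection{The direction of the gradient}

\begin{lem}\label{loc}\strut
\begin{enumerate}
\item If $u$ and $\nabla u$ vanish at $x_0\in\Omega$, then $x_0$ is an isolated zero of $\nabla u$, of negative index, and $u=o(|\nabla u|)$ as $x\to x_0$.
\item Let $x_0\in\partial\Omega$. Choose coordinates in which $x_0=0$ and the tangent cone of $\Omega$ at $x_0$ is $\{x_2>|x_1|\tan\beta\}$, with $0\le\beta<\pi/2$. There exist an integer $k\ge0$, a sign $\varepsilon$, and a quasiconformal homeomorphism $\zeta$ of the sphere mapping $\Omega$ onto the upper half-plane, with $\zeta(0)=0$, such that as $x\to0$ in $\Omega$ we have $\nabla u\ne0$, $u=o(|\nabla u|)$ and
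\begin{equation}\label{dir}
\frac{\partial_2u+i\partial_1u}{|\nabla u|}=\varepsilon e^{i\Theta}+o(1),\qquad\Theta:=-\beta+\Big(k+\frac{2\beta}\pi\Big)\arg\zeta(x).
\end{equation}
If $k\ge1$ or $\beta>0$, then $\nabla u\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{A Beltrami inequality.} Let $m=\max(1,p-1)$ under (L0), and $m=1$ under (L1). Set
$$U:=|u|^{m-1}u,\qquad V:=|\nabla u|^{m-1}\nabla u,\qquad f:=V_2+iV_1,\qquad W:=(f,U).$$
Then $W\in W^{1,2}\cap L^\infty(\Omega)$, by \eqref{CM} in the case (L0), and $|\nabla U|\le C|W|$. We claim that
\begin{equation}\label{qr}
|DV|^2\le-C_1\det DV+C_2|W|^2\quad\text{a.e. in }\Omega.
\end{equation}
On $\{V=0\}$ we have $DV=0$ a.e. Elsewhere we use the identity
$$|A^{1/2}HA^{1/2}|^2=(\tr AH)^2-2\det H,$$
valid for symmetric matrices with $A>0$ and $\det A=1$. If $m=1$, then \eqref{nd} holds with a uniformly elliptic $A$, also under (L0), since $|u|^{p-1}|\nabla u|^{2-p}\le|u|+|\nabla u|$ for $p\le2$. We normalize $A$ and take $H=D^2u$. If $m>1$, then $DV=AH$, where $H=|\nabla u|^{p-2}D^2u$, $A$ has eigenvalues $1$ and $p-1$, and $\tr AH=-\lambda g(u)$. This proves \eqref{qr}.

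Since $\det Df=-\det DV$, \eqref{qr} yields a measurable $\mu$ with $\|\mu\|_\infty<1$ such that $|W_{\bar z}-\mu W_z|\le C|W|$, where $z=x_1+ix_2$.

Let $\zeta$ be a quasiconformal map of $\Omega$ onto the upper half-plane with $\zeta_{\bar z}=\mu\zeta_z$; we refer to \cite{AIM} for the standard properties of such maps. As $\Omega$ is a quasidisc, $\zeta$ extends quasiconformally to the sphere. Regard $W$ as a function of $\zeta$. It is still $W^{1,2}$ on bounded sets. The chain rule and the higher integrability of $D\zeta^{-1}$ give
\begin{equation}\label{cr}
|W_{\bar\zeta}|\le h|W|,\qquad h=C|D\zeta^{-1}|\in L^q\text{ on bounded sets},\quad q>2.
\end{equation}

We recall Carleman's similarity principle (see \cite[Section 2.3]{MS}): given a matrix function $B\in L^q$, $q>2$, there is locally a continuous invertible matrix $P\in W^{1,q}$ with $P_{\bar\zeta}=BP$. If $F\in L^2$ solves $F_{\bar\zeta}=BF$, then $P^{-1}F$ is holomorphic by Weyl's lemma. So near any point $\zeta_0$, either $F\equiv0$ or
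\begin{equation}\label{sim}
F=(\zeta-\zeta_0)^k(\mathbf c+o(1)),\qquad k\ge0,\quad\mathbf c=(c_1,c_2)\in\mathbb C^2\setminus\{0\}.
\end{equation}

\emph{Proof of (1).} As $\Omega$ is connected and $u\ne0$, \eqref{sim} holds for $W$ at every interior point. At $\zeta(x_0)$ we have $k\ge1$, and then $c_2=0$ because $U$ is real. Thus $U=o(|f|)$, and $\nabla u$ has index $-k$.

\emph{Proof of (2).} We normalize $\zeta$ so that $\zeta(0)=0$. Let $\vartheta(s)$ be the angle of the tangent to $\partial\Omega$ at $\zeta^{-1}(s)$, $s\in\R$. It is nondecreasing, and $\vartheta(0\pm)=\pm\beta$.

For a.e.\ $s$, the trace of $f$ at $s$ is its approximate limit, and $y=\zeta^{-1}(s)$ is not a corner. Quasiconformal maps preserve points of density \cite{GK}, so $\nabla u$ has an approximate limit $\xi$ at $y$, relative to $\Omega$. The rescalings $u(y+\rho x)/\rho$ then subconverge to a Lipschitz function which has gradient $\xi$ in the tangent half-plane and vanishes outside it. Hence $\xi$ is normal to $\partial\Omega$. In other words, $e^{i\vartheta}f$ is real a.e.\ on $\R$.

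Choose continuity points $\pm r$ of $\vartheta$, with $r>0$ so small that $\sigma:=(\vartheta(r)-\vartheta(-r))/\pi<1$. Consider the Schwarz--Christoffel factor
$$E(\zeta):=\exp\Big(i\vartheta(r)-\frac1\pi\int_{-r}^r\log(\zeta-s)\,d\vartheta(s)\Big).$$
It is holomorphic in the half-plane, and $\arg E=\vartheta$ a.e.\ on $(-r,r)$. As $\zeta\to0$,
\begin{equation}\label{E}
\arg E=\beta-\tfrac{2\beta}\pi\arg\zeta+o(1),\qquad|E|\ge c|\zeta|^{-2\beta/\pi}.
\end{equation}
By Jensen's inequality, $|E|$ is at most an average of the functions $|\zeta-s|^{-\sigma}$. Thus $E\in L^2$ near $0$, and $E(\cdot+i\eta)$ is bounded in $L^{q_0}(-r,r)$ for some $q_0>1$. It converges a.e., and hence in $L^1(-r,r)$, as $\eta\downarrow0$.

Therefore $F:=EW$ satisfies \eqref{cr} and attains real boundary values in $L^1(-r,r)$. Its extension by $F(\bar\zeta)=\overline{F(\zeta)}$ solves $F_{\bar\zeta}=BF$ in the sense of distributions near $0$, with $B\in L^q$. So \eqref{sim} holds at $\zeta_0=0$. On the real axis $Ef$ is real and $EU=0$, so $c_1\in\R\setminus\{0\}$ and $c_2=0$. All the assertions now follow from $f=E^{-1}\zeta^k(c_1+o(1))$ and \eqref{E}.
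\end{proof}

Let us draw some consequences. If $k=0$, then $\varepsilon\partial_2u\ge c|\nabla u|$ near $x_0$, so $\varepsilon u>0$ there. We call $x_0$ a \emph{positive} or \emph{negative} boundary point, according to $\varepsilon$.

If $k\ge1$ we call $x_0$ \emph{singular}. In this case there is $\eta>0$ such that, near $x_0$,
\begin{equation}\label{thin}
\varepsilon u>0\ \text{ if }\arg\zeta<\eta,\qquad(-1)^k\varepsilon u>0\ \text{ if }\arg\zeta>\pi-\eta.
\end{equation}
Indeed, $\zeta$ is quasisymmetric near $0$. If $\arg\zeta(x)$ is small, then the vertical segment from $x$ down to $\partial\Omega$ is short compared with $|x|$, so $\arg\zeta$ stays small on it. There $\varepsilon\partial_2u>0$ by \eqref{dir}, whence $\varepsilon u(x)>0$. The other case is similar.

At a singular boundary point the limit directions of $\nabla u$ fill at least a half-circle. By \eqref{dir}, this does not happen at nearby boundary points. Hence the set $S$ formed by the singular boundary points and the points in Lemma \ref{loc}(1) is \emph{finite}. At each point of $S$ we have $\nabla u\to0$ and $u=o(|\nabla u|)$.

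\subsection{The second variation}
Under (L0) we set
$$\mathcal R:=\{\nabla u\ne0\},\quad K:=\{\nabla u=0,\ u\ne0\},\quad w_1:=|\nabla u|^{p-2}\one_{\mathcal R},\quad w_0:=|u|^{p-2}.$$
Under (L1) we set $\mathcal R:=\Omega\setminus S$, $K:=\emptyset$ and $w_0=w_1:=(|u|+|\nabla u|)^{p-2}$.

By Lemma \ref{loc}, $K$ is a compact subset of $\Omega$, and $\mathcal R$ contains a collar. Moreover:
\begin{itemize}
\item[(W1)] $w_1(|u|+|\nabla u|)^2\le C(|u|+|\nabla u|)^p$ outside any neighbourhood of $K$.
\item[(W2)] $w_0\in L^s_{loc}(\Omega\setminus S)$ for some $s>1$, and $w_0(|u|+|\nabla u|)^2$ is integrable outside any neighbourhood of $S$.
\end{itemize}
For (W2) under (L0), note that $\nabla u\ne0$ on $\{u=0\}\cap(\Omega\setminus S)$. Near a nonsingular boundary point, $|u|^{p-2}|\nabla u|\le C\varepsilon\partial_2(|u|^{p-2}u)$, which is integrable along vertical lines.

Let $\mathcal T$ be the space of Lipschitz functions $\psi$ with compact support in $\Omega\setminus S$, such that $\psi/u$ is locally constant near $K$. We set
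$$Q(\psi,\varphi):=\int_\Omega D^2L(u,\nabla u)\big[(\psi,\nabla\psi),(\varphi,\nabla\varphi)\big],\qquad Q(\psi):=Q(\psi,\psi),$$
where $L_{\xi\xi}$ is read as zero on $K$. This form is bounded with respect to the norm $\|\psi\|_Q^2:=\int_\Omega(w_1|\nabla\psi|^2+w_0\psi^2)$. Having Morse index at most one means:
\begin{itemize}
\item[(HQ)] $Q$ is not negative definite on any two-dimensional subspace of $\mathcal T$.
\end{itemize}

\begin{lem}\label{index}
If (HY) holds for a nodal cone $Y$ containing $u$, then (HQ) holds.
\end{lem}

\begin{proof}
For $\psi\in\mathcal T$ we have $I(u+s\psi)=\frac{s^2}2Q(\psi)+o(s^2)$, uniformly on bounded subsets of finite-dimensional subspaces. Near $K$ this follows from homogeneity. Elsewhere it follows from Taylor's formula and dominated convergence: if $p<2$, the remainder of $G$ is bounded by $Cs^2|u|^{p-2}\psi^2$.

On the support of $\psi$, the set $\Gamma=\{u=0\}$ is a regular curve. Differentiating the integral over $\{u+s\psi>0\}$, and using the equation together with $L_\xi(0,\xi)\cdot\xi=pL(0,\xi)>0$, we get
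$$I((u+s\psi)_\pm)=\pm s\,\ell(\psi)+o(s),\qquad\ell(\psi):=(1-p)\int_\Gamma\frac{L(0,\nabla u)}{|\nabla u|}\,\psi .$$
Here $\ell\ne0$, since $u$ changes sign.

Suppose that $Q$ is negative definite on a plane of $\mathcal T$. After a small perturbation of the plane, $\ell$ does not vanish identically on it. For $s>0$ small and $\psi$ in its unit circle, we have $u+s\psi\in Y$ and $I(u+s\psi)<0$. So the two open sets $\{\psi:I((u+s\psi)_\pm)<0\}$ cover the circle. Both are nonempty, since $\ell$ is odd. They intersect, which contradicts (HY).
\end{proof}

Let $J:=e\cdot\nabla u+tu$, with $e\in\R^2$ and $t\in\R$. Then
\begin{equation}\label{jac}
Q(J,\psi)=0\qquad\forall\,\psi\in\mathcal T.
\end{equation}
For $J=u$ this follows from homogeneity, and for $J=e\cdot\nabla u$ by differentiating the equation. Under (L0) we use here \eqref{CM}, and the fact that the derivatives of $|\nabla u|^{p-2}\nabla u$ vanish a.e.\ on $K$.

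We call a nodal domain $\omega$ of $J$ a \emph{Dirichlet domain} if $J(x)\to0$ as $x\to\partial\omega$ within $\omega$.

\begin{lem}\label{two}
Assume (HQ), and let $\omega_1\ne\omega_2$ be Dirichlet domains of $J$. Then there is $(c_1,c_2)\ne(0,0)$ such that $c_1J\one_{\omega_1}+c_2J\one_{\omega_2}$ is a constant multiple of $J$ on each component of $\mathcal R$.
\end{lem}

\begin{proof}
Let $\omega$ be a Dirichlet domain, say with $J>0$ in $\omega$. Let $\chi\in C^\infty(\R^2)$ be zero near $S$ and one near $K$. We first show that $\chi J\one_\omega$ is a $\|\cdot\|_Q$-limit of functions of $\mathcal T$ supported in $\omega$.

Set $T_\eta(s):=\mathrm{sign}(s)(|s|-\eta)_+$. We test \eqref{jac} with $\chi_1^2(J-\eta)_+\one_\omega$, where the cut-off $\chi_1$ vanishes near $S\cup K$. We also test the equation of $e\cdot\nabla u$ with $\chi_2^2T_\eta(e\cdot\nabla u)$, where $\chi_2\in C_c^\infty(\{u\ne0\})$ equals one near $K$. Both test functions lie in $\mathcal T$. The resulting Caccioppoli inequalities, with (W1) and (W2), give $\|\chi J\one_\omega\|_Q<\infty$ as $\eta\to0$.

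If $t=0$ or $K=\emptyset$, we approximate by $\chi(J-\eta)_+\one_\omega$. Otherwise $J\neq0$ on $K$, so $K\cap\omega$ is compact. We then take $\chi_3\in C_c^\infty(\omega)$ with $0\le\chi_3\le1$ and $\chi_3=1$ near $K\cap\omega$, and we approximate by
$$\chi\,\big(T_\eta(e\cdot\nabla u)+tu-2\eta(1-\chi_3)\big)_+\one_\omega .$$
This function equals $tu$ near $K\cap\omega$ and vanishes near $\partial\omega$. In both cases dominated convergence proves the claim.

Applying the claim to $\chi^2$, we get $Q(J,\chi^2J\one_\omega)=0$, and hence
$$Q(\chi J\one_\omega)=\int_\omega J^2L_{\xi\xi}[\nabla\chi,\nabla\chi].$$
Choose $\chi$ equal to one outside the $\rho$-neighbourhood of $S$, with $|\nabla\chi|\le C/\rho$. The last integral tends to zero with $\rho$, by (W1) and because $(u,\nabla u)\to0$ at $S$. So there are $\psi_{i,n}\in\mathcal T$, supported in $\omega_i$, such that
$$Q(\psi_{i,n})\to0,\qquad Q(\psi_{i,n},\varphi)\to Q(J\one_{\omega_i},\varphi)\quad\forall\,\varphi\in C_c^\infty(\mathcal R).$$

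Suppose that the two functionals $Q(J\one_{\omega_i},\cdot)$ are independent on $C_c^\infty(\mathcal R)$. Choose $\varphi_1,\varphi_2$ with $Q(J\one_{\omega_i},\varphi_j)=-\delta_{ij}$. The matrix of $Q$ on the pair $\psi_{i,n}+s\varphi_i$ converges to $-2s\,\mathrm{Id}+O(s^2)$. This contradicts (HQ) for $s>0$ small.

Thus a nontrivial combination $\psi=c_1J\one_{\omega_1}+c_2J\one_{\omega_2}$ solves the linearized equation in $\mathcal R$. In the plane, unique continuation holds for uniformly elliptic equations in divergence form with bounded first order coefficients and a potential in $L^s$, $s>1$ \cite{A2}. This applies locally in $\mathcal R$, by (W2). Since $\psi-c_iJ$ vanishes in $\omega_i$, it vanishes in each component of $\mathcal R$ meeting $\omega_i$. In the other components $\psi=0$.
\end{proof}

For second eigenfunctions, the first assertion below is known \cite{CFG2}.

\begin{cor}\label{conn}
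If (HQ) holds and $u$ changes sign, then $\{u>0\}$ and $\{u<0\}$ are connected, and $S\subset\partial\Omega$.
\end{cor}

\begin{proof}
Apply Lemma \ref{two} to $J=u$ and two of its nodal domains, and call $\psi$ the resulting function. Near each point of $\Omega\setminus S=\mathcal R\cup\{u\ne0\}$, it is a constant multiple of $u$. This set is connected and $\{u\ne0\}$ is dense in it, so $\psi=cu$ with $c\ne0$. Hence there is no third nodal domain.

Near an isolated critical point of index $-k<0$ of a $C^1$ function, the corresponding level set consists of $k+1$ curves crossing at that point \cite[Lemma 3.1]{AM}. So a point of $S\cap\Omega$ would be surrounded by at least four sectors in which $u$ has alternating signs. By the Jordan curve theorem, $\{u>0\}$ and $\{u<0\}$ could not both be connected.
\end{proof}

\subsection{A closed nodal line cannot touch the boundary}

\begin{prop}\label{touch}
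Assume (HQ). If $u$ changes sign and has no negative boundary point, then $S=\emptyset$ and $u>0$ in a collar.
\end{prop}

\begin{proof}
By Corollary \ref{conn}, we only have to exclude a singular point $x_0\in\partial\Omega$. We use the notation of Lemma \ref{loc}(2). By \eqref{thin}, $\varepsilon=1$ and $k\ge2$ is even. For $(\tau,t)\in[-\beta,\beta]\times\R$ let
$$e_\tau:=(\cos\tau,\sin\tau),\qquad J:=e_\tau\cdot\nabla u+tu.$$
As $x\to x_0$ we have, locally uniformly in $(\tau,t)$,
\begin{equation}\label{sin}
J/|\nabla u|=\sin(\Theta+\tau)+o(1).
\end{equation}
Let $\gamma_+:=\{\Theta=\pi/2\}$ and $\gamma_-:=\{\Theta=k\pi-\pi/2\}$. These are two rays in the variable $\zeta$, and $\pm J>0$ on $\gamma_\pm$ near $x_0$. Let $\omega_\pm=\omega_\pm(\tau,t)$ be the nodal domain of $J$ containing the initial part of $\gamma_\pm$.

Let $\Sigma_\pm(\tau)$ be the nonempty set of points $y\in\partial\Omega\setminus S$ which are not corners and satisfy $\mp e_\tau\cdot\nu(y)>0$. At such a point $J/|\nabla u|\to-e_\tau\cdot\nu(y)$, so $\pm J>0$ near $y$. We set
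$$\Lambda_\pm:=\{(\tau,t):\ \omega_\pm\supset\Omega\cap B(y,r)\text{ for some }y\in\Sigma_\pm(\tau)\text{ and }r>0\}.$$
These sets are open in $[-\beta,\beta]\times\R$. Indeed, the sign of $J$ is stable on $\gamma_\pm$ near $x_0$, near $y$, and on a compact path joining the two. We shall reach a contradiction by showing that they are disjoint and nonempty, and that they cover $[-\beta,\beta]\times\R$.

\emph{They are disjoint.} The vector $e_\tau$ spans a supporting line at $x_0$. So, going counterclockwise from $x_0$, all of $\Sigma_-$ comes before $\Sigma_+$. If $(\tau,t)\in\Lambda_+$, there is a simple arc in $\omega_+$ which starts at $x_0$ along $\gamma_+$ and ends at a point of $\Sigma_+$. Since $\arg\zeta$ is larger on $\gamma_-$ than on $\gamma_+$, this arc separates the initial part of $\gamma_-$ from $\Sigma_-$. Thus $(\tau,t)\notin\Lambda_-$.

\emph{They are nonempty.} Let $\tau=\beta$. By \eqref{thin} and \eqref{sin}, we have $u>0$ and $e_\beta\cdot\nabla u>0$ on an initial part $\gamma$ of a ray with $\arg\zeta>0$ small. For all $t\ge0$ we then have $J>0$ on $\gamma$. Moreover $\gamma\subset\omega_+$, because $J>0$ between $\gamma$ and $\gamma_+$ near $x_0$.

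Fix $y\in\Sigma_+(\beta)$ and $r>0$ such that $u>0$ and $e_\beta\cdot\nabla u>0$ in $\Omega\cap B(y,r)$. By Corollary \ref{conn}, this set is joined to $\gamma$ by a compact path in $\{u>0\}$. For $t$ large we have $J>0$ on this path, so $(\beta,t)\in\Lambda_+$. In the same way, using a ray with $\arg\zeta$ close to $\pi$, we get $(-\beta,-t)\in\Lambda_-$ for $t$ large.

\emph{They cover.} Let $(\tau,t)\notin\Lambda_+\cup\Lambda_-$. Suppose that $x_j\in\omega_+$, $x_j\to y\in\partial\Omega$ and $J(x_j)\ge c>0$. By Lemma \ref{loc}(2), $y$ is neither singular nor a corner. So $y\in\Sigma_+$ and $(\tau,t)\in\Lambda_+$, which is false. Hence $\omega_+$ is a Dirichlet domain, and so is $\omega_-$.

Both meet a collar contained in $\mathcal R$. By Lemma \ref{two}, $J$ vanishes in this collar outside $\omega_+\cup\omega_-$. But near a point of $\Sigma_+$ we have $J>0$, and this region lies in neither $\omega_+$ nor $\omega_-$.
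\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{smooth}}
Let $D\ni0$ be a smooth convex domain with positive curvature. A sign-changing critical point $u\in C^\infty(\overline D)$ of $I$ on $W_0^{1,p}(D)$ will be called \emph{admissible} if $(u,\nabla u)\ne0$ in $\overline D$, $\partial_\nu u<0$ on $\partial D$, and its Morse index is at most one. Up to a translation, and to replacing $L(t,\xi)$ by $L(-t,-\xi)$, we have to show that admissible functions do not exist.

Let $u$ be admissible. Its linearized operator $\mathcal L$ is symmetric, smooth and uniformly elliptic. It has the sign-changing Dirichlet eigenfunction $u$, with eigenvalue $0$. So $0$ is its second eigenvalue.

Put $w:=-L_{\xi\xi}[\nu,\nu]\,\partial_\nu u>0$ on $\partial D$. If $\mathcal L\phi=0$, Green's formula with $u$, $\partial_1u$ and $\partial_2u$ gives
\begin{equation}\label{green}
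\int_{\partial D}w\,\phi=0,\qquad\text{and}\qquad\int_{\partial D}w\,\nu\,\partial_\nu\phi=0\ \text{ if }\phi|_{\partial D}=0.
\end{equation}

\emph{Step 1: the Dirichlet kernel of $\mathcal L$ is $\R u$.} Otherwise it contains some $\phi\ne0$ with $\int_{\partial D}w\,(x\cdot\nu)\,\partial_\nu\phi=0$. By unique continuation $\partial_\nu\phi\not\equiv0$, so $\partial_\nu\phi$ changes sign. By Courant's theorem $\phi$ has two nodal domains. By the Jordan curve theorem, $\partial D$ then splits into two arcs, with $\partial_\nu\phi\ge0$ on one and $\partial_\nu\phi\le0$ on the other.

If the tangent lines at their endpoints meet at a point $z$, set $h:=(x-z)\cdot\nu$. If both are parallel to $e$, set $h:=e\cdot\nu$. Then $h$ has opposite strict signs in the two open arcs, so $\int_{\partial D}w\,h\,\partial_\nu\phi\ne0$. This contradicts \eqref{green} and the choice of $\phi$.

\emph{Step 2: continuation.} Suppose that $\Omega\ni0$ carries an admissible function. Let $B$ be the unit disc and $\Omega_s:=(1-s)\Omega+sB$, $0\le s\le1$. These domains have positive curvature, and there is a smooth family of diffeomorphisms $\Psi_s:\overline B\to\overline{\Omega_s}$.

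Let $u$ be admissible on $D=\kappa_0\Omega_{s_0}$. We pull the equation on $\kappa\Omega_s$ back to $B$ by $\kappa\Psi_s$. The unknowns are $\kappa>0$ and a function $v\in C^{2,\alpha}(\overline B)$ vanishing on $\partial B$, with $\int_Bv^2$ prescribed. Since $(u,\nabla u)\ne0$, this equation is smooth near the given solution. Its derivative with respect to $(v,\kappa)$ is Fredholm of index zero.

If $(\dot v,\dot\kappa,\dot s)$ solves the linearized equation, then $\phi:=\dot v\circ(\kappa_0\Psi_{s_0})^{-1}-\Xi\cdot\nabla u$ satisfies $\mathcal L\phi=0$, where
$$\Xi:=\frac{\dot\kappa}{\kappa_0}\,x+\dot s\,\kappa_0\,\partial_s\Psi_{s_0}\circ(\kappa_0\Psi_{s_0})^{-1}.$$
By \eqref{green}, $\int_{\partial D}w\,\partial_\nu u\;\Xi\cdot\nu=0$. As $x\cdot\nu\ge c\kappa_0$, we obtain
\begin{equation}\label{had}
|\dot\kappa|\le C_0\kappa_0|\dot s|,
\end{equation}
where $C_0$ depends only on the family $\Psi_s$.

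If $\dot s=0$, then $\dot\kappa=0$, and $\dot v=0$ by Step 1 and the normalization. So the implicit function theorem gives a smooth branch of solutions for $s$ near $s_0$. They are admissible, because the third eigenvalue of $\mathcal L$ stays positive while $0$ remains an eigenvalue. By \eqref{had}, $|(\log\kappa)'|\le C_0$ along the branch.

\emph{Step 3: compactness.} Let $\mathcal S$ be the set of $s\in[0,1]$ such that $\kappa\Omega_s$ carries an admissible function for some $\kappa$ with $|\log\kappa|\le C_0s$. We show that $\mathcal S$ is closed.

Let $u_j$ be admissible on $\kappa_j\Omega_{s_j}$, with $\max|u_j|=1$ and $(\kappa_j,s_j)\to(\kappa,s)$. The inequality \eqref{nd} holds with uniform constants. In smooth planar domains, uniformly elliptic equations with measurable coefficients and zero boundary data satisfy $\|v\|_{C^{1,\alpha}}\le C(\|v\|_\infty+\|\tr(AD^2v)\|_\infty)$ \cite[Section 12.2]{GT}. By interpolation, $(u_j)$ is bounded in $C^{1,\alpha}$. It is also bounded in $W^{2,2}$, by \eqref{qr}, since $\int\det D^2u_j\ge0$ in a convex domain.

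So a subsequence converges in $C^1$, after pulling back, to a solution $u$ on $\kappa\Omega_s$ with $\partial_\nu u\le0$. This solution changes sign: otherwise, by Hopf's lemma, $u_j$ would have one sign for $j$ large. It satisfies (HQ), since the second variations converge on each $\psi\in\mathcal T$. By Hopf's lemma it has no negative boundary point. Proposition \ref{touch} and Hopf's lemma give $S=\emptyset$ and $\partial_\nu u<0$. Hence $u$ is smooth and admissible.

\emph{Step 4: the disc.} We have $0\in\mathcal S$, so $1\in\mathcal S$ by Steps 2 and 3. Let $u$ be admissible on a disc. By Step 1 its angular derivative is a multiple of $u$, so it vanishes by periodicity. Thus $u$ is radial.

Between an interior nodal circle and the boundary there is a radius $r_0$ with $u'(r_0)=0$. Then $\partial_1u$ has a Dirichlet domain in each half of $B(0,r_0)$. By Lemma \ref{two}, $\partial_1u$ vanishes outside $B(0,r_0)$, which contradicts $\partial_\nu u<0$. \qed

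\subsection{Two remarks on convergence}

\begin{lem}\label{bar}
Let $u_n\to u$ uniformly in $\overline\Omega$, where $u_n\in X\cap C(\overline\Omega)$ vanishes on $\partial\Omega$ and $-\Delta_pu_n\le C(u_n)_+^{p-1}$. If $u<0$ in $\Omega$ near some boundary point, then for $n$ large $u_n<0$ in a disc of $\Omega$ which touches $\partial\Omega$.
\end{lem}

\begin{proof}
Choose $z\in\Omega$ such that $u<0$ in $\Omega\cap B(z,3\rho)$, where $\rho=\dist(z,\partial\Omega)$. Set $h:=\delta(e^{-m\rho^2}-e^{-m|x-z|^2})$. For $m$ large, $-\Delta_ph\ge c>0$ in $D:=\Omega\cap\{\rho/2<|x-z|<2\rho\}$. For $\delta>0$ small, $u<h$ in $\overline{B(z,\rho/2)}$.

Note that $h\ge0$ on $\partial\Omega$ and $h>0$ on $\partial B(z,2\rho)$. So for $n$ large we have $u_n\le h$ on $\partial D\cup B(z,\rho/2)$, and $-\Delta_pu_n\le c$ in $D$. By comparison, $u_n\le h<0$ in $B(z,\rho)$.
\end{proof}

\begin{lem}\label{meas}
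Let $u_n\in C(\Omega)$ converge locally uniformly to a nontrivial solution $u$ of \eqref{P}. Assume that all nodal domains of all $u_n$ have measure at least $c_0>0$.
\begin{enumerate}
\item If each $u_n$ changes sign, then so does $u$.
\item If $u>0$ in a collar, then $u_n\ge0$ in a fixed collar for $n$ large.
\end{enumerate}
\end{lem}

\begin{proof}
If $u\ge0$, say, then $u>0$, so $|\{u_n<0\}|\to0$. This proves (1).

For (2), let $d=\dist(\cdot,\partial\Omega)$ and suppose that $u>0$ in $\{d<2\delta\}$. Take $\delta'<\delta$ with $|\{d<\delta'\}|<c_0$. For $n$ large, $u_n>0$ on $\{\delta'\le d\le\delta\}$. A component of $\{u_n<0\}$ meeting $\{d<\delta\}$ would then lie in $\{d<\delta'\}$, which is too small.
\end{proof}

The assumption on the measure holds whenever $\int_\omega|\nabla u_n|^p\le C\int_\omega|u_n|^p$ for each nodal domain $\omega$, by Poincar\'e's inequality. In all the cases below, this is obtained by testing the equation with $u_n\one_\omega$.

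\subsection{Proof of Theorem \ref{main}}
Let $I_\lambda$ be the functional given by (L0). Let $\mathcal E$ be the set of sign-changing solutions of \eqref{P} with $\lambda=\lambda_*$ and $\|u\|_p=1$. Set
$$\mathcal M:=\{v\in X:\|v_\pm\|_p=1,\ I_{\lambda_*}(v_\pm)\le0\}.$$
By the compactness of the embedding $X\subset L^p(\Omega)$, we have $\mathcal M\ne\emptyset$. Lemma \ref{crit} gives $\mathcal M=\Pi\mathcal E$, since the strong maximum principle excludes $\theta\in\{0,1\}$. A sign-changing solution of \eqref{P} has $I_\lambda(u_\pm)=0$, so $\lambda\ge\lambda_*$. This proves the first assertion.

By Lemma \ref{index}, each $u\in\mathcal E$ satisfies (HQ). By the uniform Lipschitz and interior $C^{1,\alpha}$ bounds, and by Lemma \ref{meas}(1), $\mathcal E$ is compact in $C(\overline\Omega)$. We shall prove that
$$\mathcal C:=\{u\in\mathcal E: u>0\text{ in a collar}\}$$
is empty. Assume the contrary.

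\emph{Step 1: a cone around $\mathcal C$.} By Proposition \ref{touch}, $\mathcal C$ consists of those $u\in\mathcal E$ having no negative boundary point. It is closed in $\mathcal E$ by Lemma \ref{bar}, and open in $\mathcal E$ by Lemma \ref{meas}(2). So $\Pi\mathcal C$ and $\Pi(\mathcal E\setminus\mathcal C)$ are compact in $L^p(\Omega)$. They are disjoint, as $\Pi$ preserves signs. Hence there is $d>0$ such that
\begin{equation}\label{iso}
v\in\mathcal M,\quad\dist_{L^p}(v,\Pi\mathcal C)\le d\quad\Longrightarrow\quad v\in\Pi\mathcal C.
\end{equation}
Let $Y:=\{v\in Y_0:\dist_{L^p}(\Pi v,\Pi\mathcal C)<d\}$.

\emph{Step 2: smooth homogeneous approximations.} Let $\Omega_n\uparrow\Omega$ be smooth convex domains with positive curvature, and $X_n:=W_0^{1,p}(\Omega_n)$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. With $\epsilon=1/n$ and $\delta=\epsilon^{2/(p-1)}$, set
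$$G_n(t,\xi):=G(t)\,\chi\Big(\frac{\delta|\xi|}{|t|}\Big),\qquad L_{n,\lambda}(t,\xi):=\frac1p\Big[(|\xi|^2+\epsilon^2t^2)^{p/2}-\lambda G_n(t,\xi)\Big],$$
where $G_n(0,\xi):=0$. The function $G_n$ is $p$-homogeneous and smooth away from the origin, and $|\partial_tG_n|\le C|t|^{p-1}$. Its derivative $D_\xi G_n$ is supported in $\{\delta|\xi|/2\le|t|\le\delta|\xi|\}$, where
\begin{equation}\label{small}
|D_\xi G_n|\le C\delta^p|\xi|^{p-1},\quad|D^2_\xi G_n|\le C\delta^p|\xi|^{p-2},\quad|\partial_tD_\xi G_n|\le C\epsilon^2|\xi|^{p-2}.
\end{equation}
So $L_{n,\lambda}$ satisfies (L1) for $n$ large and $0\le\lambda\le\lambda_*+1$. The corresponding functional $I_{n,\lambda}$ is weakly lower semicontinuous. Moreover $I_{n,\lambda}\ge I_\lambda$, and $I_{n,\lambda}\to I_\lambda$ pointwise.

\emph{Step 3: minimization over $Y$.} Let $\lambda_n$ be the infimum of those $\lambda\in[0,\lambda_*+1]$ for which there is $v\in X_n$ with
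\begin{equation}\label{adm}
\|v_\pm\|_p=1,\qquad\dist_{L^p}(v,\Pi\mathcal C)\le d,\qquad I_{n,\lambda}(v_\pm)\le0.
\end{equation}
Clearly $\lambda_n\ge\lambda_*$. Approximating an element of $\mathcal C$ by functions in $C_c^\infty(\Omega)$, we see that $\lambda_n\to\lambda_*$. By lower semicontinuity, some $v_n$ satisfies \eqref{adm} with $\lambda=\lambda_n$.

The sequence $(v_n)$ is bounded in $X$. Along a subsequence it converges in $L^p(\Omega)$ to some $v\in\mathcal M$, and $v\in\Pi\mathcal C$ by \eqref{iso}. Thus $v_n\in Y$ for $n$ large.

By the definition of $\lambda_n$, the functional $I_{n,\lambda_n}$ satisfies (HY) for the nodal cone $Y\cap X_n$. Lemma \ref{crit} provides a critical point $u_n\in X_n$ of this functional, which is a nonnegative combination of $(v_n)_+$ and $(v_n)_-$. We normalize it by $\|u_n\|_p=1$.

\emph{Step 4: regularity and convergence.} Write $L=L_{n,\lambda_n}$. Uniformly in $n$, we have
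$$L_\xi\cdot\xi\ge c|\xi|^p-C|t|^p,\qquad|L_\xi|+|L_t|\le C(|t|+|\xi|)^{p-1}.$$
So $(u_n)$ is bounded in $X$ and, by Moser iteration, in $L^\infty(\Omega)$. To apply (R) we add a variable, and set
$$\tilde u_n(x,x_3):=e^{\epsilon x_3}u_n(x),\qquad\mathcal A(\xi,\xi_3):=\big(L_\xi(\xi_3/\epsilon,\xi),\ |(\xi,\xi_3)|^{p-2}\xi_3\big).$$
By \eqref{small}, $D\mathcal A$ differs from the derivative of $|(\xi,\xi_3)|^{p-2}(\xi,\xi_3)$ by $O(\epsilon)|(\xi,\xi_3)|^{p-2}$. By homogeneity, in $\Omega_n\times(-1,1)$ we have
$$\mathrm{div}\,\mathcal A(\nabla\tilde u_n)=e^{(p-1)\epsilon x_3}\Big[L_t(u_n,\nabla u_n)+(p-1)\epsilon^2\big(|\nabla u_n|^2+\epsilon^2u_n^2\big)^{\frac{p-2}2}u_n\Big].$$
The right-hand side is bounded by $C(1+|\nabla\tilde u_n|)^{p-1}$. By (R), $u_n\in C^{1,\alpha}(\overline{\Omega_n})$, and $(u_n)$ is bounded in $C^{1,\alpha}_{loc}(\Omega)$.

By Hopf's lemma, a critical point of one sign has no zero in $\Omega_n$. So $u_n$ changes sign and $\Pi u_n=v_n$. Along a subsequence, $u_n\to u$ in $L^p(\Omega)$ and in $C^1_{loc}(\Omega)$, where $u$ solves \eqref{P} with $\lambda=\lambda_*$. By Lemma \ref{meas}(1), $u\in\mathcal E$. Since $\Pi u=v$, we have $u\in\mathcal C$.

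By Lemma \ref{meas}(2) and Hopf's lemma, $u_n>0$ in the part of $\Omega_n$ lying in a fixed collar of $\Omega$, and $\partial_\nu u_n<0$ on $\partial\Omega_n$. Outside this collar, $(u_n,\nabla u_n)$ converges uniformly to $(u,\nabla u)$, which does not vanish by Corollary \ref{conn}. Hence, for $n$ large, $(u_n,\nabla u_n)\ne0$ in $\overline{\Omega_n}$ and $u_n\in C^\infty(\overline{\Omega_n})$. By Lemma \ref{index}, its Morse index is at most one. This contradicts Theorem \ref{smooth}, so $\mathcal C=\emptyset$.

\emph{Step 5: conclusion.} Let $u\in\mathcal E$. We have shown that $u$ has a negative boundary point. Applying this to $-u$, with $a$ and $b$ interchanged, we see that it also has a positive one. Both kinds of points form open subsets of $\partial\Omega$.

By Corollary \ref{conn}, the nodal set is a closed one-dimensional $C^1$ submanifold of $\Omega$, across which $u$ changes sign. It accumulates at $\partial\Omega$ only in the finite set $S$. So each of its components $\Gamma$ is either a Jordan curve, or an arc whose ends converge to points of $S$.

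In both cases $\Gamma$ divides $\Omega$ into two parts. The connected sets $\{u>0\}$ and $\{u<0\}$ lie in different parts, so $\Gamma$ is the whole nodal set. Since each part is adjacent to an arc of $\partial\Omega$, the curve $\Gamma$ must be an arc with two distinct endpoints. \qed

\section{An application to superlinear pdes}

Let $r>p$, and consider the problem
\begin{equation}\label{LE}
-\Delta_pu=|u|^{r-2}u,\qquad u\in W_0^{1,p}(\Omega),
\end{equation}
with energy $\Phi(u)=\frac1p\|\nabla u\|_p^p-\frac1r\|u\|_r^r$ and Nehari set $\mathcal N$. For subcritical $r$, its ground states relative to $Y_0$, or least energy nodal solutions, are the minimizers of $\Phi$ over $\{v\in Y_0:v_\pm\in\mathcal N\}$.

Their nodal set is known to reach the boundary in radial and Steiner symmetric domains \cite{AP,BK}. The same is known in convex planar domains for $p=2$ and $r$ close to $2$ \cite{GTr}. We extend the last result to every $p$.

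\begin{cor}
Let $\Omega\subset\R^2$ be a bounded convex domain and $p>1$. There exists $r_0>p$ such that, for $p<r<r_0$, the closure of the nodal set of every least energy nodal solution of \eqref{LE} meets $\partial\Omega$.
\end{cor}

\begin{proof}
We pass to the limit as in \cite{GP}. Let $u_r$ be such a solution, and let $\phi$ be a second eigenfunction of \eqref{eig}. Projecting $\phi_\pm$ on $\mathcal N$, we get
$$\|u_r\|_r^r\le\sum_\pm\big(\|\nabla\phi_\pm\|_p^p/\|\phi_\pm\|_r^p\big)^{r/(r-p)}.$$
So $\mu_r:=\|u_r\|_r^{r-p}$ satisfies $\limsup_{r\downarrow p}\mu_r\le\lambda_2(p)$.

The functions $w_r:=u_r/\|u_r\|_r$ solve $-\Delta_pw_r=\mu_r|w_r|^{r-2}w_r$. For $r$ close to $p$ they are uniformly bounded, by Moser iteration. Hence they are uniformly Lipschitz and bounded in $C^{1,\alpha}_{loc}(\Omega)$. Along any sequence $r\downarrow p$, they subconverge uniformly to an eigenfunction $w$ of \eqref{eig}, with eigenvalue at most $\lambda_2(p)$.

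By Lemma \ref{meas}(1), $w$ changes sign, so it is a second eigenfunction. By Theorem \ref{main}, it has both positive and negative boundary points. Applying Lemma \ref{bar} to $\pm w_r$, we conclude that $w_r$ takes both signs in every collar, for $r$ close to $p$. Therefore it has a zero in every collar.
\end{proof}

Our method needs homogeneity and planar topology. It does not decide the question for \eqref{LE} with $r$ far from $p$, nor for \eqref{eig} in higher dimensions.

\begin{thebibliography}{99}

\bibitem{AP} A. Aftalion, F. Pacella, Qualitative properties of nodal solutions of semilinear elliptic equations in radially symmetric domains, C. R. Math. Acad. Sci. Paris 339 (2004), 339--344.

\bibitem{A1} G. Alessandrini, Nodal lines of eigenfunctions of the fixed membrane problem in general convex domains, Comment. Math. Helv. 69 (1994), 142--154.

\bibitem{A2} G. Alessandrini, Strong unique continuation for general elliptic equations in 2D, J. Math. Anal. Appl. 386 (2012), 669--676.

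\bibitem{AM} G. Alessandrini, R. Magnanini, The index of isolated critical points and solutions of elliptic equations in the plane, Ann. Scuola Norm. Sup. Pisa 19 (1992), 567--589.

\bibitem{ADS} T. V. Anoop, P. Dr\'abek, S. Sasi, On the structure of the second eigenfunctions of the $p$-Laplacian on a ball, Proc. Amer. Math. Soc. 144 (2016), 2503--2512.

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, Elliptic partial differential equations and quasiconformal mappings in the plane, Princeton Univ. Press, 2009.

\bibitem{BDG} J. Benedikt, P. Dr\'abek, P. Girg, The second eigenfunction of the $p$-Laplacian on the disk is not radial, Nonlinear Anal. 75 (2012), 4422--4435.

\bibitem{BN} L. Bers, L. Nirenberg, On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications, Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali, Cremonese, Roma, 1955, 111--140.

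\bibitem{B} V. Bobkov, On the nodal set conjecture for the $p$-Laplacian in circularly symmetric domains, arXiv:2602.01210.

\bibitem{BK} V. Bobkov, S. Kolonitskii, On a property of the nodal set of least energy sign-changing solutions for quasilinear elliptic equations, Proc. Roy. Soc. Edinburgh Sect. A 149 (2019), 1163--1173.

\bibitem{CM} A. Cianchi, V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, Arch. Ration. Mech. Anal. 229 (2018), 569--599.

\bibitem{CFG} M. Cuesta, D. de Figueiredo, J.-P. Gossez, The beginning of the Fu\v cik spectrum for the $p$-Laplacian, J. Differential Equations 159 (1999), 212--238.

\bibitem{CFG2} M. Cuesta, D. de Figueiredo, J.-P. Gossez, A nodal domain property for the $p$-Laplacian, C. R. Acad. Sci. Paris 330 (2000), 669--673.

\bibitem{FRS} G. M. Figueiredo, H. Ramos Quoirin, K. Silva, Ground states of elliptic problems over cones, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 189.

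\bibitem{GK} F. W. Gehring, J. C. Kelly, Quasi-conformal mappings and Lebesgue density, Ann. of Math. Studies 79, Princeton Univ. Press, 1974, 171--179.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, Elliptic partial differential equations of second order, 2nd ed., Springer, 1983.

\bibitem{GP} C. Grumiau, E. Parini, On the asymptotics of solutions of the Lane--Emden problem for the $p$-Laplacian, Arch. Math. 91 (2008), 354--365.

\bibitem{GTr} C. Grumiau, C. Troestler, Nodal line structure of least energy nodal solutions for Lane--Emden problem, C. R. Math. Acad. Sci. Paris 347 (2009), 767--771.

\bibitem{HHN} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, N. Nadirashvili, The nodal line of the second eigenfunction of the Laplacian in $\R^2$ can be closed, Duke Math. J. 90 (1997), 631--640.

\bibitem{J} D. Jerison, The first nodal line of a convex planar domain, Internat. Math. Res. Notices (1991), no. 1, 1--5.

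\bibitem{Lb} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic equations, Nonlinear Anal. 12 (1988), 1203--1219.

\bibitem{L1} C.-S. Lin, On the second eigenfunctions of the Laplacian in $\R^2$, Comm. Math. Phys. 111 (1987), 161--166.

\bibitem{L2} C.-S. Lin, Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$, Manuscripta Math. 84 (1994), 13--19.

\bibitem{Ma} J. J. Manfredi, $p$-harmonic functions in the plane, Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem{MS} D. McDuff, D. Salamon, $J$-holomorphic curves and symplectic topology, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Me} A. D. Melas, On the nodal line of the second eigenfunction of the Laplacian in $\R^2$, J. Differential Geom. 35 (1992), 255--263.

\bibitem{P1} L. E. Payne, Isoperimetric inequalities and their applications, SIAM Rev. 9 (1967), 453--488.

\bibitem{P2} L. E. Payne, On two conjectures in the fixed membrane eigenvalue problem, Z. Angew. Math. Phys. 24 (1973), 721--729.

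\bibitem{PRSS} D. S. Pereira, H. Ramos Quoirin, J. R. Santos J\'unior, K. Silva, Nehari type characterizations of the mountain pass level on cones, arXiv:2611.28326.

\bibitem{Sa} S. Sakaguchi, Concavity properties of solutions to some degenerate quasilinear elliptic Dirichlet problems, Ann. Scuola Norm. Sup. Pisa 14 (1987), 403--421.

\bibitem{Su} J. Sun, On the nodal set of the second eigenfunction of the Laplacian in convex domains in $\R^n$, arXiv:2611.19340.

\bibitem{T} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, J. Differential Equations 51 (1984), 126--150.

\end{thebibliography}
\end{document}
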